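\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{definition}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}

\newcommand{\F}{{\mathcal F}}
\newcommand{\R}{{\mathcal R}}
\newcommand{\T}{{\mathcal T}}
\newcommand{\E}{{\mathcal E}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\h}{{\mathfrak h}}
\newcommand{\mr}{{\mathbb R}}
\newcommand{\mc}{{\mathbb C}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\newcommand{\no}[1]{\mathopen{:}#1\mathclose{:}}

\begin{document}

\title{The $1/N$ Expansion of Matrix Quantum Fields\\ Beyond Formal Power Series}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Hollands constructed the gauge invariant interacting fields of a hermitian
$N\times N$ matrix field as formal power series in $1/N$ and the 't~Hooft coupling.
We prove that in two spacetime dimensions the $1/N$ expansion holds for the
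non-perturbative theory, without ultraviolet cutoff. (i) For any polynomial
interaction in a sufficiently small region, the sum of all graphs of a given order
in $1/N$ converges, and the resulting series in $1/N^2$ is asymptotic to the exact
correlation functions, with remainder at most $C^{J+1}(2J)!\,N^{-2J}$ after $J$ terms.
(ii) For the quartic theory on a cylinder, the normalized fields obey energy bounds
that are uniform in $N$, at every positive coupling. (iii) At weak coupling, the
vacuum Wightman functions of that theory have complete asymptotic expansions in
$1/N^2$ for all times, and the truncated $l$-point function is of order $N^{2-2l}$.
The proofs rest on a number operator estimate in which the particle number is
replaced by the longest row of a Young diagram.
\end{abstract}

\section{Introduction}

An expansion of a physical model in a small parameter raises two mathematical
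questions. The first is whether its coefficients are well defined. The second is
whether they approximate the model. For the $1/N$ expansion of matrix valued fields,
due to 't~Hooft~\cite{th}, even the first question is not trivial, because each
coefficient is a sum over infinitely many Feynman graphs. The second is harder. At
fixed $N$ the perturbation series diverges, and the usual constructive estimates
require a coupling that tends to zero faster than 't~Hooft's scaling allows.

Hollands~\cite{ho} gave a local formulation of the $1/N$ expansion in Lorentzian
signature, based on the algebraic approach of~\cite{bf,df}. His main result
(proposition~2 of~\cite{ho}) is that an interacting field with $T$ traces and $n$
factors of the basic field, multiplied by $N^{-T-n/2}$, is a formal power series
in $1/N$ and the 't~Hooft coupling. This holds in any dimension. The convergence
questions are explicitly left aside there.

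Some answers are known in other settings. The number of planar graphs grows only
exponentially~\cite{knn,bipz}, and Euclidean planar series were summed
in~\cite{th2,ri}. Field equations with values in the algebras of free probability,
which correspond formally to $N=\infty$, have been solved locally in
time~\cite{chp}. These works start from the planar theory. A comparison with finite
$N$ is available for matrix integrals~\cite{em,gm}, for lattice gauge theories at
strong coupling~\cite{cj}, for exactly solvable models such as one-matrix quantum
mechanics and pure Yang-Mills theory in the plane~\cite{bipz,le}, and for Euclidean
{\em vector} models in two dimensions~\cite{ku,szz}. We know of no such result, even
at leading order, for an interacting relativistic matrix field with propagating
degrees of freedom in the continuum.

In this article we answer both questions for the matrix $P(\phi)_2$ theories,
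directly in real time. The main results are propositions~\ref{p1}, \ref{p2}
and~\ref{p3}. The central difficulty is to show that the quantum dynamics keeps the
matrices bounded in operator norm. Energy conservation does not show this, since the
energy is of order $N^2$ and might concentrate in one row. Nor can one restrict
to an event on which the norm is bounded, as one does for random matrices, since the
fields at different times do not commute. We use instead an integer valued operator
$\Lambda$, the largest number of quanta that can be found in one row or column in
any basis of $\mc^N$.

\medskip

The paper is organized as follows. In section~2 we introduce norms on the gauge
invariant Wick polynomials of the free field and bound sums over their contractions.
In section~3 we define $\Lambda$ and show that these polynomials are bounded,
uniformly in $N$, on the states with $\Lambda=O(N)$.

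In section~4 we treat arbitrary polynomial interactions in small regions. We show
that the interacting fields are approximated, up to exponentially small errors, by
partial sums of the series of~\cite{ho}, and we deduce the $1/N$ expansion of their
correlation functions (proposition~\ref{p1}).

Sections~5 and~6 remove the restriction to short times for the quartic theory on a
cylinder. In section~5 we prove that $\Lambda=O(N)$ in all states of low energy, at
any coupling (proposition~\ref{p2}). In section~6 we obtain the $1/N$ expansion of
the Wightman functions at weak coupling (proposition~\ref{p3}). Section~7 describes
the origin of the methods and what remains open.

\section{Wick polynomials of the free matrix field}

Let space be $\mr$ or a circle of length $L$, let $\h$ be its $L^2$ space, and let
$\omega=(m^2-\partial_x^2)^{1/2}$ with $m>0$. The free hermitian matrix field $\phi$
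acts on the Fock space $\F$ over $\h\otimes\mc^N\otimes\mc^N$, with vacuum $\Omega$
and Hamiltonian $H_0$. We put $X=N^{-1/2}\phi$ and $\tr=N^{-1}\Tr$. Products of
normalized traces of $X$ then have exactly the normalization of the interacting
fields in~\cite{ho}. With $k$ labelling an orthonormal basis of $\h$, we normalize
the annihilation operators by
\[
[a_{ij}(k),a_{i'j'}(k')^\dagger]=N^{-1}\delta_{ii'}\delta_{jj'}\delta_{kk'} .
\]
A {\em letter} is one of the matrices $a(k)$, $a^*(k)$, where
$a^*_{ij}=a_{ji}^\dagger$. A {\em monomial} of degree $d$ is an expression
\begin{equation}\label{mon}
N^{-2h}\sum_{k_1,\dots,k_d}w(k_1,\dots,k_d)\,
\no{\tr\big(x_1(k_1)x_2(k_2)\cdots\big)\cdots\tr\big(\cdots x_d(k_d)\big)},
\end{equation}
where $x_s\in\{a,a^*\}$, and where the integer $h\ge0$ and the kernel $w\in\ell^2$ do
not depend on $N$. A {\em Wick polynomial} $A$ is a formal finite sum of monomials.
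For $\rho\ge1$ we set
\[
\|A\|_\rho=\sum_{\text{monomials}}N^{-2h}\rho^d\,\|w\|_{\ell^2}.
\]
This quantity does not increase with $N$, and the free time evolution preserves it.
The {\em local fields}
\begin{equation}\label{loc}
\cO(t,f)=\int f(x)\,\no{\textstyle\prod_j\tr X(t,x)^{d_j}}\,dx,
\qquad f\in L^2\text{ real},
\end{equation}
are Wick polynomials with $\|\cO(t,f)\|_1\le C\|f\|_{L^2}$. Indeed, $1/\omega(k)$ lies
in every $L^p$ with $p>1$, so its convolution powers are bounded. The local fields are
self-adjoint multiplication operators in the Schr\"odinger representation at time $t$.

Throughout, $C$ and $c$ are positive constants that are independent of $N$ and may
change from line to line, and $N$ is assumed to exceed a fixed threshold. The lemmas
of this section and the next hold for any separable $\h$.

A {\em contraction} of Wick polynomials $A_0,\dots,A_n$ consists of a monomial from
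each $A_i$ and a set of disjoint pairs of letters. Each pair contains an annihilator
and a creator from different factors. The value of the contraction is obtained by
replacing each pair by its commutator and normal ordering the rest. The contraction
is {\em connected} if the pairs connect all $n+1$ factors. A pair $x,x'$ acts on the
traces by one of the rules
\begin{equation}\label{rules}
\tr(xBx'B')\to\tr B\,\tr B',\qquad \tr(xB)\tr(x'B')\to N^{-2}\tr(BB').
\end{equation}
So every contraction is a monomial, and by Wick's theorem a product of Wick
polynomials is a Wick polynomial.

Let $G$ be a Gaussian hermitian matrix with
${\mathbb E}\,G_{ij}G_{i'j'}=N^{-1}\delta_{ij'}\delta_{ji'}$. The standard bound
${\mathbb P}(\|G\|>t)\le e^{-cNt^2}$ for $t\ge C$ gives an absolute constant $C_0\ge1$
with ${\mathbb E}\|G\|^d\le C_0^d$ for $d\le N$. We write $\rho^\sharp=6(\rho+C_0)$.

\begin{lem}\label{l1}
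Suppose that the degrees of $A_0,\dots,A_n$ add up to at most $N$.
\begin{enumerate}
\item[(a)] $\|A_0\cdots A_n\|_\rho\le\prod_i\|A_i\|_{\rho^\sharp}$.
\item[(b)] Every connected contraction of $A_0,N^2A_1,\dots,N^2A_n$ is a monomial,
i.e., it contains no positive power of $N$. The norms $\|\cdot\|_\rho$ of all these
contractions add up to at most $n!\prod_i\|A_i\|_{\rho^\sharp}$. If for each choice
of monomials the pairs of a spanning tree are prescribed, the factor $n!$ can be
omitted.
\end{enumerate}
\end{lem}

\begin{proof}
Fix the monomials, with kernels $w_i$ and total degree $d$. The kernel of any
contraction has norm at most $\prod\|w_i\|$, as one sees by attaching one factor at a
time and using the Cauchy-Schwarz inequality. The rules~\eqref{rules} are also the
Wick rules for $G$. Consider a product of traces of lengths $d_j$, and let
$N^{-2h({\mathcal P})}$ be the factor produced by a set ${\mathcal P}$ of pairs.
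Summing over all ${\mathcal P}$, without restriction, gives
\begin{equation}\label{gue}
\sum_{\mathcal P}N^{-2h({\mathcal P})}\rho^{\,\sum d_j-2|{\mathcal P}|}
={\mathbb E}\prod_j\tr(G+\rho)^{d_j}\le(\rho+C_0)^{\sum d_j}.
\end{equation}
This proves (a). A connected contraction contains a spanning tree rooted at $A_0$.
Such a tree is specified by choosing, for each $i\ge1$, a letter of $A_i$ and its
partner. There are at most $2^dd^n\le n!\,6^d$ choices. Contract the $n$ pairs of the
tree first. Each joins two different traces, so together they cancel the factor
$N^{2n}$. The sum over the remaining pairs is bounded by~\eqref{gue}.
\end{proof}

\section{Operator estimates that are uniform in $N$}

The free theory has the symmetry $U(N)\times U(N)$, acting on the two indices of
$a_{ij}$ separately. Its generators are
\[
E_{ii'}=N\sum_{k,j}a_{ij}(k)^\dagger a_{i'j}(k),\qquad
E'_{jj'}=N\sum_{k,i}a_{ij}(k)^\dagger a_{ij'}(k).
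\]
For a unit vector $e\in\mc^N$, with projection $\pi_e$, the operators
$N\sum_k\no{\Tr(a^*\pi_ea)}$ and $N\sum_k\no{\Tr(a\pi_ea^*)}$ count the quanta in
row $e$ and in column $e$. We denote them by $n_\nu$, where $\nu$ stands for $e$
together with the choice of row or column. Let $d\nu$ be the uniform probability
measure on these labels.

The isotypic components of $\F$ are labelled by pairs of Young diagrams
$(\lambda,\lambda')$. On such a component we define
\[
\Lambda=\max(\lambda_1,\lambda_1'),\qquad\Theta=1+\Lambda/N .
\]
Let $P_r$ be the projection onto $\F_r=\{\Lambda\le r\}$. The operator $\Lambda$
commutes with $H_0$ and with every $n_\nu$. The particle number is at most $N\Lambda$,
so $\F_r$ consists of finite particle vectors.

\begin{lem}\label{l2}
\begin{enumerate}
\item[(a)] $\F_r$ is the intersection of the spectral subspaces $\{n_\nu\le r\}$.
A polynomial of degree $d$ in the $a_{ij},a_{ij}^\dagger$ changes $\Lambda$ by at
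most $d$.
\item[(b)] For $v\in\mc^N\otimes\F_r$ one has
$\sum_k\|a(k)v\|^2\le N^{-1}(r+N-1)\|v\|^2$. The same holds for the transposed
matrices $a(k)^t$.
\item[(c)] If $F\ge0$ is increasing and convex, then $\int F(n_\nu)\,d\nu$ is a scalar
on each isotypic component, and $\int F(n_\nu)\,d\nu\ge2^{-N}F(\Lambda/2)$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) The intersection is invariant under the group, and the largest eigenvalue of
$E_{11}$ in the irreducible representation $V_\lambda$ is $\lambda_1$. This gives the
first claim. The second follows because $a_{ij}$ and $a_{ij}^\dagger$ change each
$n_\nu$ by at most one.

(b) The sum equals $N^{-1}\langle v,\sum e_{jj'}\otimes E'_{jj'}\,v\rangle$, where
$e_{jj'}$ are the matrix units. Let
$c(\lambda)=\sum_i\lambda_i(\lambda_i+N+1-2i)$ be the quadratic Casimir. On the summand
$V_{\lambda-\epsilon_i}$ of $\bar\mc^N\otimes V_\lambda$, the operator
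$\sum e_{jj'}\otimes E'_{jj'}$ equals
$\frac12(c(\lambda)+N-c(\lambda-\epsilon_i))=\lambda_i+N-i$. For $a^t$, use $E$ in
place of $E'$.

(c) The average over $e$ commutes with the group, so on $V_\lambda$ it is a scalar. We
evaluate it in a highest weight vector. There $n_\nu$ has mean
$\sum\lambda_i|e_i|^2\ge\lambda_1|e_1|^2$, and $|e_1|^2\ge\frac12$ with probability
$2^{1-N}$. Now use Jensen's inequality. The choice of row or column costs a further
factor $\frac12$.
\end{proof}

The next lemma is the basic estimate of this paper. Put $\rho(r)=(6+2r/N)^{1/2}$.

\begin{lem}\label{l3}
A Wick polynomial of degree at most $N$ satisfies
\begin{equation}\label{ntau}
\|AP_r\|\le\|A\|_{\rho(r)} .
\end{equation}
This remains true if numerical matrices of norm at most $1$ are inserted between the
letters. If in each monomial one of them has rank at most one, the bound improves by
a factor $1/N$.
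\end{lem}

\begin{proof}
A normalized trace is an average of diagonal matrix elements. With a rank one
insertion it is $1/N$ times a single matrix element. A product of matrix elements is
a matrix element of one word with rank one insertions. It therefore suffices to
consider
\[
M(k)=\langle e,x_1(k_1)b_1x_2(k_2)b_2\cdots x_d(k_d)e'\rangle,
\qquad \|e\|,\|e'\|,\|b_s\|\le1,
\]
and to show for unit vectors $\varphi\in\F_r$, $\varphi'\in\F_{r+d}$ that
\begin{equation}\label{hs}
\sum_k|\langle\varphi',\no{M(k)}\varphi\rangle|^2\le\rho(r)^{2d}.
\end{equation}
We may let each $k_s$ run over a finite set.

We first remove the normal ordering. Let $\Gamma:\F\to\F\otimes\F$ be the second
quantization of the isometry $f\mapsto2^{-1/2}(f,f)$. The annihilators of the two
copies satisfy $a^{(1)}\Gamma=a^{(2)}\Gamma=2^{-1/2}\Gamma a$. Let $\hat M(k)$ be
$M(k)$ with all annihilators taken from the first copy and all creators from the
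second. The entries of its letters commute with each other, and
$\no{M(k)}=2^{d/2}\Gamma^*\hat M(k)\Gamma$. By lemma~\ref{l2}(a), $\Gamma$ maps
$\F_r$ into $\F_r\otimes\F_r$.

The left side of~\eqref{hs} is now $2^d$ times the matrix element of
$\sum_k\hat M(k)\otimes\hat M(k)^\dagger$ between $\Gamma\varphi'\otimes\Gamma\varphi$
and $\Gamma\varphi\otimes\Gamma\varphi'$. Write $\bar x$ for the entrywise adjoint of
$x$. Since the entries commute,
\[
\sum_k\hat M(k)\otimes\hat M(k)^\dagger
=\langle e\otimes\bar e,\,T_1(b_1\otimes\bar b_1)T_2\cdots T_d\;e'\otimes\bar e'\rangle,
\qquad T_s=\sum_kx_s(k)\otimes\bar x_s(k).
\]
Each $T_s$ has the form $\sum_ky(k)^*z(k)$, where $y$ and $z$ are $a$ and $a^t$ in some
order, acting on different tensor factors. By the Cauchy-Schwarz inequality and
lemma~\ref{l2}(b), $T_s$ has norm at most $1+r'/N$ on
$\mc^N\otimes\mc^N\otimes\F_{r'}^{\otimes4}$. It maps this space into the
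corresponding one with $r'+1$. Only $r'\le r+2d$ occurs, so the left side
of~\eqref{hs} is at most $2^d(1+(r+2d)/N)^d\le\rho(r)^{2d}$.
\end{proof}

Let $A^{[j]}$ be the part of $A$ that changes a given $n_\nu$ by $j$. Conjugation by
$e^{i\vartheta n_\nu}$ inserts $1+(e^{\pm i\vartheta}-1)\pi_e$ next to each letter. So
$e^{i\vartheta n_\nu}Ae^{-i\vartheta n_\nu}-A$ is a telescoping sum of terms with a
rank one insertion. Taking Fourier coefficients in $\vartheta$, we obtain for $A$ of
degree $d\le N$
\begin{equation}\label{row}
\|A^{[j]}P_r\|\le2dN^{-1}\|A\|_{\rho(r)}\qquad(j\ne0).
\end{equation}
Thus an interaction of size $N^2$ feeds any single row at a rate of order $N$ only.

\section{The interacting field theory in small regions}

Let $I$ be a time interval containing $0$. We consider the interaction $N^2V(t)$, where
\[
V(t)=\sum_i\cO_i(t,\theta_i(t,\cdot)),\qquad\theta_i\in L^1(I,L^2),
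\]
is a finite sum of local fields of degree at most $D$, possibly with real
coefficients that are polynomials in $N^{-2}$. This is 't~Hooft's scaling, since
$N^2\tr X^4=N^{-1}\Tr\phi^4$. No sign condition is imposed. We put
$\kappa=\sup_N\int_I\|V(t)\|_1\,dt$.

Bounded couplings of any size give a small $\kappa$ once they are cut off outside a
small double cone. Such cutoffs are the starting point of the construction
in~\cite{bf,ho}. A quadratic term can cancel the mass in that region, and the
conformal factor of a curved two-dimensional metric can be absorbed into the
$\theta_i$. So massless theories and curved spacetimes are included locally.

By an {\em evolution} we mean a family of operators with $\|U(t)\|\le1$ such that
\begin{equation}\label{evol}
U(t)^*\varphi=\varphi+iN^2\int_0^tU(s)^*V(s)\varphi\,ds
\end{equation}
for all finite particle vectors $\varphi$. For time independent couplings,
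$e^{itH_0}e^{-itH}$ is an evolution whenever $H$ is a self-adjoint extension of
$H_0+N^2V(0)$, for instance the Glimm-Jaffe Hamiltonian~\cite{gj}. Evolutions always
exist. Indeed, let $U_r(t)$ be the unitary propagator of the bounded operators
$N^2P_rV(t)P_r$. The functions $U_r(t)^*\varphi$ are equicontinuous, and any weak
limit along a sequence $r\to\infty$ satisfies~\eqref{evol}. Our results hold for every
evolution.

\begin{lem}\label{l4}
Let $\kappa$ be sufficiently small, depending only on $D$. For a unit vector
$\varphi\in\F_N$, put $\varphi(t)=U_{6N}(t)\varphi$. Then for $t\in I$,
\[
\|(1-P_{6N-D})\varphi(t)\|\le Ce^{-N},\qquad\|U(t)\varphi-\varphi(t)\|\le Ce^{-N/3}.
\]
\end{lem}

\begin{proof}
Write $P=P_{6N}$. The vector $e^{n_\nu}\varphi(t)$ evolves with the generator
\[
N^2PVP+N^2\sum_{0<|j|\le D}(e^j-1)PV^{[j]}P .
\]
The first term is self-adjoint. By~\eqref{row} the second has norm at most
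$CN\|V(t)\|_1$. For small $\kappa$, Gronwall's inequality gives
$\|e^{n_\nu}\varphi(t)\|\le e^{3N/2}$. Averaging the square over $\nu$ and using
lemma~\ref{l2}(c), we get $\langle\varphi(t),e^\Lambda\varphi(t)\rangle\le2^Ne^{3N}$.
This implies the first bound.

The derivative of $U(t)^*\varphi(t)$ is $iN^2U(t)^*(1-P)V(t)\varphi(t)$, and
$(1-P)VP_{6N-D}=0$. So $\|U(t)^*\varphi(t)-\varphi\|\le CN^2e^{-N}$ by
lemma~\ref{l3}. Finally,
$\|U(t)\varphi-\varphi(t)\|^2\le2-2\,{\rm Re}\langle\varphi,U(t)^*\varphi(t)\rangle$.
\end{proof}

We next estimate the perturbation series. Take $t\ge0$; negative times are treated in
the same way. For a Wick polynomial $A$ of degree $d$, define $A_0(s)=A$ and
\[
A_n(s)=i^n\int_{t>s_1>\dots>s_n>s}[N^2V(s_n),\dots[N^2V(s_1),A]\dots]\,ds_1\cdots ds_n .
\]
For $A=\cO(t,f)$, the $A_n=A_n(0)$ are the terms of the series of retarded products
that defines the interacting field in~\cite{ho}. The nested commutator is a signed sum
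of distinct connected contractions. The factor $n!$ in lemma~\ref{l1}(b) is cancelled
by the ordering of the times. Hence, if $\int_0^t\|V(s)\|_{\rho^\sharp}ds\le\frac14$,
$n\ge1$ and $d+Dn\le N$, then
\begin{equation}\label{dyson}
\|A_n(s)\|_\rho\le\int_0^t\|\dot A_n(s')\|_\rho\,ds'\le4^{-n}\|A\|_{\rho^\sharp}.
\end{equation}
The partial sum $B(s)=\sum_{n<q}A_n(s)$ satisfies $B(t)=A$ and
\begin{equation}\label{ode}
\dot B+i[N^2V,B]=-\dot A_q .
\end{equation}

For a general evolution, products of unbounded Heisenberg fields need not be defined.
We therefore set
\[
A_V=U(t)^*\chi(A)U(t),\qquad\chi(x)=\max(-\xi,\min(x,\xi)),
\]
where $A=\cO(t,f)$ and $\xi\ge2\|A\|_5$ is a constant independent of $N$. The
proposition shows that the choice of $\xi$ has only an exponentially small effect. No
such truncation occurs in the statements of sections~5 and~6.

\begin{prop}\label{p1}
There is $\kappa_0>0$, depending only on $D$, such that the following holds for
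$\kappa\le\kappa_0$.
\begin{enumerate}
\item[(a)] Let $A$ be a local field of degree $d$ at a time in $I$. If $d+Dq\le N$, then
\[
\Big\|\Big(A_V-\sum_{n<q}A_n\Big)P_N\Big\|\le C(4^{-q}+e^{-cN}).
\]
\item[(b)] Let $A^1,\dots,A^l$ be local fields at arbitrary times in $I$. Write the
$n$-th order of perturbation theory as
\[
\sum_{n_1+\dots+n_l=n}\langle\Omega,A^1_{n_1}\cdots A^l_{n_l}\Omega\rangle
=\sum_hc_{n,h}N^{-2h}.
\]
Then each series $G_h=\sum_nc_{n,h}$ converges absolutely, and for all $J\ge0$,
\begin{equation}\label{gevrey}
\Big|\langle\Omega,A^1_V\cdots A^l_V\Omega\rangle-\sum_{h<J}G_hN^{-2h}\Big|
\le C^{J+1}(2J)!\,N^{-2J}.
\end{equation}
The corresponding truncated function is $O(N^{2-2l})$.
\end{enumerate}
\end{prop}

\begin{proof}
Take $\rho=1^\sharp$, so that $\rho>5>\rho(7N)$. Choose $\kappa_0$ so that
lemma~\ref{l4} and~\eqref{dyson} apply.

(a) Let $\varphi$, $\varphi(t)$ and $P$ be as in lemma~\ref{l4} and its proof. With
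$p=\lfloor N/d\rfloor$, lemma~\ref{l3} gives $\|A^p\varphi(t)\|\le(\xi/2)^p$. Therefore
\[
\|(\chi(A)-A)\varphi(t)\|\le\xi^{1-p}\|A^p\varphi(t)\|\le\xi2^{-p}.
\]
Together with lemma~\ref{l4}, this gives
$A_V\varphi=U(t)^*A\varphi(t)+O(e^{-cN})$. By~\eqref{evol} and~\eqref{ode},
\[
\frac d{ds}U(s)^*B(s)\varphi(s)=U(s)^*\big(-\dot A_q+iN^2B(1-P)V\big)\varphi(s).
\]
Integrate from $0$ to $t$. By lemma~\ref{l3} and~\eqref{dyson}, the first term
contributes at most $C4^{-q}$. By the same estimates and lemma~\ref{l4}, the second
contributes at most $CN^2e^{-N}$.

(b) Let $d$ be the total degree of the $A^j$, and put $d_n=d+Dn$. Apply
lemma~\ref{l1}(a) and~\eqref{dyson} with the matrix size equal to $d_n$. The $c_{n,h}$
do not depend on the matrix size, so
\begin{equation}\label{coef}
\sum_h|c_{n,h}|\,d_n^{-2h}\le C(n+1)^l4^{-n}\le C2^{-n}.
\end{equation}
In particular the series $G_h$ converge absolutely.

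Now take $q=\lfloor(N-d)/lD\rfloor$ and replace the $A^j_V$ by their partial sums,
starting from the right. The vectors that arise are bounded and lie in $\F_N$, so (a)
applies at each step. In the product of the partial sums, the terms of total order at
least $q$ contribute $O(2^{-q})$. Thus
\[
\langle\Omega,A^1_V\cdots A^l_V\Omega\rangle=\sum_{n<q}\sum_hc_{n,h}N^{-2h}+O(e^{-cN}).
\]
For $n<q$ we have $d_n\le N$, and by~\eqref{coef} the terms with $h\ge J$ add up to at
most $C2^{-n}(d_n/N)^{2J}$. For $n\ge q$ we have $d_n\ge cN$, and the terms with $h<J$
add up to at most $C2^{-n}(d_n/cN)^{2J}$. Since $\sum_n2^{-n}d_n^{2J}\le C^{J+1}(2J)!$
and $e^{-cN}\le(2J)!\,(cN)^{-2J}$, we obtain~\eqref{gevrey}.

The expansion of the truncated function is found by combining these absolutely
convergent series order by order. Only connected contractions of
$A^1_{n_1},\dots,A^l_{n_l}$ remain. By lemma~\ref{l1}(b) they contain the factor
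$N^{-2(l-1)}$.
\end{proof}

\section{Energy bounds for arbitrary coupling}

Lemma~\ref{l4} cannot be iterated indefinitely, because the admissible time step
shrinks as $\Lambda/N$ grows. To reach all times we use the positivity of the
interaction. From now on space is the circle, $k$ labels the momentum, and
\[
H=H_0+W,\qquad W=gN^2V,\qquad V=\int\no{\tr X(0,x)^4}\,dx,\qquad g\ge0 .
\]
A subscript $\mu$ means that only the modes $|k|\le\mu$ of $X$ are kept. The entries of
$X_\mu(0,x)$ have variance $c_\mu/N$, with $c_\mu\le C\log(2+\mu)$. Among four momenta
with sum zero, the two largest are comparable. Hence
\begin{equation}\label{uv}
\|V-V_\mu\|_1^2\le C\sum_{|k|>\mu}k^{-2}\log^2(2+|k|)\le C\mu^{-1/2}\qquad(\mu\ge1).
\end{equation}

We use the following standard facts at fixed $N$~\cite{ne,gj,sh}. The operator $H$ is
essentially self-adjoint and bounded below, it has compact resolvent, and its lowest
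eigenvalue $E$ is simple. Moreover $H_\mu=H_0+gN^2V_\mu$ converges to $H$ in the norm
resolvent sense. The hypercontractive proofs apply to our multicomponent field because
of~\eqref{uv} and the lower bound $\no{\tr X_\mu^4}\ge-9c_\mu^2$, which follows
from~\eqref{wick4} below. Let $\psi$ be the normalized ground state. We have
$E\le\langle\Omega,H\Omega\rangle=0$.

All computations below are made for $H_\mu$, on the Fock space of the modes
$|k|\le\mu$, with constants independent of $\mu$. We drop the subscript until we take
the limit. On this space $H_\mu$ is a Schr\"odinger operator in finitely many variables
with a confining polynomial potential. Its eigenvectors are Schwartz functions, so no
domain questions arise.

\begin{lem}\label{l5}
For every $\nu$, in the sense of forms,
\[
2(H-E)\ge m\,n_\nu-CN\log^2(1+\Theta).
\]
\end{lem}

\begin{proof}
Let $\R$ be the partial vacuum expectation over the modes in row $e$ and column $e$.
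On a Wick polynomial it replaces each letter $x$ by $(1-\pi_e)x(1-\pi_e)$. We have
$\R H\ge E$, $H_0-\R H_0\ge mn_\nu$ and $W\le H-E$. Therefore
\begin{equation}\label{cavity}
(1+N^{-1})(H-E)\ge mn_\nu+Z,\qquad Z=W-\R W+W/N .
\end{equation}

We first bound $Z_\sigma$, the operator $Z$ with a cutoff $\sigma\le\mu$. Write $X$ for
$X_\sigma(0,x)$, and put $c=c_\sigma$, $Y=(1-\pi_e)X(1-\pi_e)$ and $\eta=1-1/N$. Then
\begin{align}
\no{\tr X^4}&=\tr X^4-4c\tr X^2-2c(\tr X)^2+c^2(2+N^{-2}),\label{wick4}\\
\no{\tr Y^4}&=\tr Y^4-4c\eta\tr Y^2-2c(\tr Y)^2+c^2\eta(2\eta^2+N^{-2}).\nonumber
\end{align}
Let $u=\langle e,X^2e\rangle$ and $y=\tr X^2$. Jensen's inequality, in a basis made of
$e$ and eigenvectors of $Y$, gives $\Tr X^4-\Tr Y^4\ge u^2$. Also
$\Tr X^2-\Tr Y^2\le2u$, $\tr Y^2\le y$, and
\[
N\big((\tr X)^2-(\tr Y)^2\big)=\langle e,Xe\rangle(\tr X+\tr Y)\le u+y .
\]
Since $\no{\tr X^4}\ge y^2-6cy$, we find
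\[
N\big(\no{\tr X^4}-\no{\tr Y^4}\big)+\no{\tr X^4}\ \ge\ u^2-10cu+y^2-12cy\ \ge\ -61c^2 .
\]
Thus $Z_\sigma\ge-61gLNc_\sigma^2$.

Put $\theta=1+r/N$. The difference $W-\R W$ is a sum of terms with a rank one
insertion. So lemma~\ref{l3} and~\eqref{uv} give
\[
\|ZP_r\|\le CN\theta^2,\qquad\|(Z-Z_\sigma)P_r\|\le CN\sigma^{-1/4}\theta^2 .
\]
Choosing $\sigma=\min(\mu,\theta^8)$, we get $P_rZP_r\ge-CN\log^2(1+\theta)$.

Now take functions $f_j$ with $\sum f_j^2=1$ on $[1,\infty)$, with $f_j$ supported in
$[2^{j-1},2^{j+1}]$ and $|f_j'|\le C2^{-j}$. Then
\[
Z=\sum_jf_j(\Theta)Zf_j(\Theta)+\tfrac12\sum_j[f_j(\Theta),[f_j(\Theta),Z]] .
\]
The first sum is at least $-CN\log^2(1+\Theta)$. The second has norm at most $C/N$,
because $Z$ changes $\Lambda$ by at most $4$ and $\|ZP_r\|\le CN\theta^2$. Inserting
this in~\eqref{cavity} proves the lemma.
\end{proof}

For a real $f\in C_0^\infty(\mr\times S^1)$ we define the smeared interacting field by
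\[
\cO(f)=\int e^{itH}\cO(0,f(t,\cdot))e^{-itH}\,dt .
\]

\begin{prop}\label{p2}
For every $g\ge0$ there is a constant $C_1$, bounded for $g$ in bounded sets, such that
the spectral projections $\Pi_\E$ of $H-E$ onto $[0,\E]$ satisfy
\begin{equation}\label{agmon}
\|\Theta^N\Pi_\E\|\le\big(C_1(1+\E/N)\big)^N .
\end{equation}
Consequently, a Wick polynomial $A$ of fixed degree $d\ge1$ obeys
\begin{equation}\label{hbound}
\big\|A\,(1+(H-E)/N)^{-d-1}\big\|\le C\|A\|_1 ,
\end{equation}
and the Wightman functions $\langle\psi,\cO_1(f_1)\cdots\cO_l(f_l)\psi\rangle$ are
bounded uniformly in $N$.
\end{prop}

\begin{proof}
Put $M_p=\int(1+n_\nu/N)^pd\nu$. By lemma~\ref{l2}(c),
$2^{-N}(\Theta/2)^p\le M_p\le\Theta^p$. On each isotypic component the $M_p$ are the
moments of a positive random variable. So
\begin{equation}\label{ratio}
M_{p+1}\ge M_p^{1+1/p}\ge\tfrac14\Theta M_p\qquad(p\ge N).
\end{equation}
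Let $\varphi$ be a unit vector that maximizes $\langle\varphi,M_{2N}\varphi\rangle$ in
the finite dimensional range of $\Pi_\E$, and let $Y$ be the maximum. With
$F=(1+n_\nu/N)^N$ we have
\[
\langle F\varphi,(H-E)F\varphi\rangle
={\rm Re}\langle F^2\varphi,(H-E)\varphi\rangle-\tfrac12\langle\varphi,[F,[F,W]]\varphi\rangle .
\]
The $\nu$-average of the first term on the right is at most $\E Y$, by the
Cauchy-Schwarz inequality and the maximality of $Y$.

For the second term, let $\tilde F=(1+n_\nu/N)^{N-1}$. Then
$|F(n)-F(n')|^2\le C\tilde F(n)\tilde F(n')$ if $|n-n'|\le4$. Only the $W^{[j]}$ with
$j\ne0$ contribute to the double commutator. They change $\Lambda$ by at most $4$, so
\eqref{row} gives $\|\Theta^{-1}W^{[j]}\Theta^{-1}\|\le CN$. The second term is thus at
most $CN\|\Theta\tilde F\varphi\|^2$. By~\eqref{ratio} its average is at most $CNY$.

We bound the left side from below by lemma~\ref{l5} and average. The result is
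\[
\big\langle\varphi,\big(m(M_{2N+1}-M_{2N})-C\log^2(1+\Theta)M_{2N}\big)\varphi\big\rangle
\le C(1+\E/N)Y .
\]
By~\eqref{ratio}, this implies $\langle\varphi,\Theta M_{2N}\varphi\rangle\le\frac12\theta_0Y$
with $\theta_0=C(1+\E/N)$. Splitting at $\Theta=\theta_0$, we get
$Y\le\theta_0^{2N}+Y/2$. As $\Theta^{2N}\le8^NM_{2N}$, this proves~\eqref{agmon} for
$H_\mu$. For fixed $\E$ and large $\mu$, the states of excitation energy at most $\E$
contain no quanta with $|k|>\mu$. Norm resolvent convergence and Fatou's lemma then
give~\eqref{agmon} for $H$.

By H\"older's inequality, $\|\Theta^d\Pi_\E\|\le(C_1(1+\E/N))^d$. By lemma~\ref{l3} and
a dyadic decomposition in $\Theta$, $\|A\Theta^{-d}\|\le C\|A\|_1$. A dyadic
decomposition in the energy now gives~\eqref{hbound}.

Let ${\mathcal D}$ be the class of sequences of vectors, indexed by $N$, for which
every moment of $H-E$ is bounded uniformly in $N$. It contains $\psi$. Since
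$[H,\cO(f)]=i\cO(\partial_tf)$, the bound~\eqref{hbound} shows that $\cO(f)$ preserves
${\mathcal D}$. This proves the last claim.
\end{proof}

We record a consequence. Since $\rho(r)^2\le6(1+r/N)$, we can fix an integer $R$ such
that $\sum_{r>RN}\rho(r)^N(2C_1)^N(1+r/N)^{-N}\le e^{-N}$ for $N\ge4$. Then
\eqref{agmon} gives, for any operator $Z$ defined on the finite particle vectors,
\begin{equation}\label{tail}
\|Z(1-P_{RN})\Pi_N\|\le e^{-N}\sup_r\rho(r)^{-N}\|ZP_r\| .
\end{equation}
In particular, with $\rho_0=\rho((R+2)N)$,
\begin{equation}\label{onpsi}
\|A\psi\|\le2\|A\|_{\rho_0}\qquad(\deg A\le N).
\end{equation}
Below we take $g\le1$, so that $R$ and $\rho_0$ depend only on $m$ and $L$.

\section{The $1/N$ expansion in the vacuum}

We begin with expectation values at time zero. We recall the linked cluster
theorem~\cite{go}, which is an identity of formal power series in $g$. It says that the
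Rayleigh-Schr\"odinger ground state is proportional to $\exp(N^2\sum_ng^ns_n)\Omega$.
Here $N^2s_n$ is $(-1)^n/n!$ times the sum of the connected contractions of $n$ copies
of $N^2V$ in which no annihilator and at least one creator is left over. The copies are
placed at imaginary times $\tau_i>0$, ordered so that the times increase to the right,
and the $\tau_i$ are integrated over. A pair carries the factor
$e^{-|\tau_i-\tau_j|\omega}$, and a remaining creator carries $e^{-\tau_i\omega}$. The
theorem also says that truncated expectation values in this state are sums of
connected contractions of the observables with copies of $N^2V$.

For a given contraction, we do the time integrals using the decay along a spanning tree
and along one remaining creator. They give at most $(2/m)^n$. The proof of
lemma~\ref{l1}(b) then shows that $s_n$ is a Wick polynomial with
\begin{equation}\label{sn}
\|s_n\|_\rho\le\big(2\|V\|_{\rho^\sharp}/m\big)^n\qquad(4n\le N).
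\end{equation}

Let $\sum_ng^nc_n(A)$ be the normalized expectation value of $A$ in the formal ground
state. Each $c_n(A)=\sum_hc_{n,h}(A)N^{-2h}$ is a polynomial in $N^{-2}$.
By~\eqref{rules}, its degree in $N^{-2}$ exceeds that of $A$ by at most $\deg A+4n$.

\begin{lem}\label{l6}
There are $g_0>0$ and $\rho_1$, depending only on $m$ and $L$, with the following
property. Let $g\le g_0$, $\deg A\le N/2$ and $q\le Q=\lfloor\sqrt N/4\rfloor$. Then
\begin{gather}
\sum_{n<Q}\sum_h(2g)^n|c_{n,h}(A)|N^{-2h}\le2\|A\|_{\rho_1},\label{maj}\\
\Big|\langle\psi,A\psi\rangle-\sum_{n<q}g^nc_n(A)\Big|
\le C\big(2^{-q}+N^22^{-Q}\big)\|A\|_{\rho_1}.\label{static}
\end{gather}
\end{lem}

\begin{proof}
The radii used in this proof arise from $\rho_0$ by a fixed number of the operations
$\rho\mapsto2\rho$ and $\rho\mapsto\rho^\sharp$. Let $\rho_1$ be the largest of them.
By~\eqref{sn}, we can choose $g_0$ so that
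$\sum_{n\le Q}(2g_0)^n\|s_n\|_{\rho_1}\le\frac14$. Put $s=\sum_{n\le Q}g^ns_n$ and
$S=N^2s$. With $\alpha=(k,i,j)$, define
\[
b_\alpha=a_\alpha-[a_\alpha,S].
\]
We will show that the $b_\alpha$ almost annihilate the true ground state. For a family
$v=(v_\alpha)$ of vectors we write $|v|^2=\sum_\alpha\|v_\alpha\|^2$.

\medskip
{\em Step 1: An equation for $b\psi$.}
The finite sum $\gamma(Z)=\sum_j\frac1{j!}[\dots[Z,S]\dots,S]$, formally $e^{-S}Ze^S$,
is an automorphism of the algebra of polynomials in the $a_\alpha,a_\alpha^\dagger$. It
fixes the creators and maps $b_\alpha$ to $a_\alpha$. By lemma~\ref{l1}(b), $g\gamma(V)$
is a Wick polynomial. Let $u$ be the sum of its monomials that contain an annihilator.
Let $z$ be the sum of those that contain none and have order greater than $Q$ in $g$. By
the linked cluster theorem, $\gamma(H)\Omega$ is a multiple of $\Omega$ up to order $Q$.
Hence
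\[
\gamma(H)={\rm const}+H_0+N^2(u+z).
\]
The bounds from lemma~\ref{l1}(b) also hold with $2g$ in place of $g$, so
$\|z\|_{2\rho_0}\le C2^{-Q}$.

Introduce a second species of letters $c,c^*$, by replacing $\h$ with $\h\oplus\h$. We
identify the families $(v_\alpha)$ with the states that contain exactly one $c$-quantum.
In each monomial of $u$, replace the first annihilator by $c$ and one creator by $c^*$,
and sum over the choice of that creator. Apply $\gamma^{-1}$, which acts trivially on
$c,c^*$, and call the result ${\sf k}$. It is a Wick polynomial of degree at most $28Q$.
The choice of a creator costs at most a doubling of the radius. So two applications of
lemma~\ref{l1}(b) give $\|{\sf k}\|_{\rho_0^\sharp}\le Cg$.

Write $N^2{\sf k}=N\sum c_\alpha^\dagger K_{\alpha\beta}c_\beta$. Then the operator
matrix $K$ is the restriction of $N^2{\sf k}$ to the states with one $c$-quantum. By
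construction, $N^2\gamma^{-1}([a_\alpha,u])=\sum_\beta K_{\alpha\beta}b_\beta$. Applying
$\gamma^{-1}$ to $[a_\alpha,\gamma(H)]$ and acting on $\psi$, we obtain
\begin{equation}\label{pull}
(H-E+\omega(k))\,b_\alpha\psi=-(Kb\psi)_\alpha-N^2[a_\alpha,z]\psi .
\end{equation}

\medskip
{\em Step 2: The norm of $K$.}
Lemma~\ref{l3} applied to $N^2{\sf k}$ loses a factor $N^2$. We remove it by taking
powers. Let $p=\lceil\log N\rceil$, so that $56pQ\le N$ for large $N$. On the states
with one $c$-quantum, $(K^*K)^p$ is a sum of contractions of $2p$ factors $N^2{\sf k}^*$
and $N^2{\sf k}$ in which each $c$ except the last is paired with the $c^*$ of the next
factor. These pairs form a prescribed spanning tree. By lemma~\ref{l1}(b), $(K^*K)^p$ is
$N^2$ times a Wick polynomial whose norm $\|\cdot\|_{\rho_0}$ is at most
$\|{\sf k}\|_{\rho_0^\sharp}^{2p}$.

Let $|v|=1$ and $v_\alpha\in\F_{(R+1)N}$. In the enlarged Fock space, $v$ has
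$\Lambda\le(R+2)N$. So by Jensen's inequality and lemma~\ref{l3},
\begin{equation}\label{hess}
|Kv|\le\langle v,(K^*K)^pv\rangle^{1/2p}\le N^{1/p}\|{\sf k}\|_{\rho_0^\sharp}\le m/2,
\end{equation}
after decreasing $g_0$ if necessary.

\medskip
{\em Step 3: $b\psi$ is small.}
Let $Z=\sum a_\alpha^\dagger Z_\alpha$ be a monomial with one creator singled out.
Lemma~\ref{l3}, applied to $\sum c_\alpha^\dagger Z_\alpha$, gives
\begin{equation}\label{delete}
|(Z_\alpha\varphi)_\alpha|\le\sqrt N\,\|Z\|_{\rho(r)}\|\varphi\|\qquad(\varphi\in\F_r).
\end{equation}
By~\eqref{tail}, for $\varphi=\psi$ the left side is at most $2\sqrt N\|Z\|_{\rho_0}$.
So the last term of~\eqref{pull} has norm at most $CN^{3/2}2^{-Q}$.

On $\F_r$ we have $|a\varphi|^2\le r\|\varphi\|^2$. Together with~\eqref{delete} and
lemma~\ref{l3}, this shows that $b$ and $Kb$ have norm at most $CN^4\rho(r)^N$ on
$\F_r$, since their degrees are $O(\sqrt N)$. By~\eqref{tail}, their values on
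$(1-P_{RN})\psi$ are $O(N^4e^{-N})$. The bound~\eqref{hess} applies to $bP_{RN}\psi$.
Since $H-E+\omega\ge m$, equation~\eqref{pull} yields
$m|b\psi|\le\frac m2|b\psi|+CN^{3/2}2^{-Q}$, that is,
\begin{equation}\label{bsmall}
|b\psi|\le CN^{3/2}2^{-Q}.
\end{equation}

\medskip
{\em Step 4: Iteration.}
Define a map $\T$ on monomials as follows. If $A$ contains an annihilator, single out
the first one, write $A=\sum A_\alpha a_\alpha$, and put
$\T A=\sum A_\alpha[a_\alpha,S]$. If $A$ contains only creators, single out the first
one, write $A=\sum a_\alpha^\dagger A_\alpha$, and put
$\T A=\sum[a_\alpha,S]^\dagger A_\alpha$. In both cases the result is expanded by Wick's
theorem. Put $\T A=0$ if $A$ has degree zero, and extend $\T$ additively. Let $A|_0$ be
the part of degree zero of $A$. By~\eqref{delete} and~\eqref{bsmall},
\begin{equation}\label{sd}
\big|\langle\psi,A\psi\rangle-A|_0-\langle\psi,\T A\,\psi\rangle\big|
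\le CN^22^{-Q}\|A\|_{\rho_0}.
\end{equation}

The polynomial $\T^jA$ is a sum of connected contractions of $A$ with $j$ copies of
$N^2(s+s^*)$, labelled in the order of their appearance. This order can be
reconstructed from the contraction. Indeed, the letter singled out at each step is
determined by the earlier steps, and the new copy is the one to which it is paired. So
the $j!$ relabellings of these contractions are all distinct. For $j\le Q$ the total
degree is at most $N/2+4Q^2\le N$, and lemma~\ref{l1}(b) gives
\[
\|\T^jA\|_{\rho_0}\le(2\|s\|_{\rho_1})^j\|A\|_{\rho_1}\le2^{-j}\|A\|_{\rho_1}.
\]
This too remains true with $2g$ in place of $g$. Iterating~\eqref{sd} $Q$ times, and
using~\eqref{onpsi} for the remainder, we get
\[
\Big|\langle\psi,A\psi\rangle-\sum_{j<Q}(\T^jA)|_0\Big|\le CN^22^{-Q}\|A\|_{\rho_1}.
\]
The formal ground state is annihilated by the $b_\alpha$ up to order $Q$, and $\T$
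raises the order in $g$. So the terms of order $n<Q$ in the last sum are the
$g^nc_n(A)$. The bound at coupling $2g$ now gives~\eqref{maj}. It also shows that the
terms of order at least $q$ add up to at most $2^{1-q}\|A\|_{\rho_1}$, which
proves~\eqref{static}.
\end{proof}

For large times we will not have a convergent series in $g$, but we will have good
approximations by polynomials in $N^{-2}$. The next lemma shows that this is enough.
Its proof uses the polynomial method of~\cite{cgtv}.

\begin{lem}\label{l7}
Let $|x_N|\le C$. Suppose that for each $q\ge1$ there is a polynomial $p_q$ of degree at
most $Cq$ with
\begin{equation}\label{approx}
|x_N-p_q(N^{-2})|\le Ce^{-q}\qquad\text{for all }N\ge Cq^2 .
\end{equation}
Then the $h$-th coefficient of $p_q$ has a limit $x^{(h)}$ as $q\to\infty$, and
$x_N=\sum_{h<J}x^{(h)}N^{-2h}+O(N^{-2J})$ for every $J$. The bounds depend only on $C$
and $J$.
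\end{lem}

\begin{proof}
Put $p_0=0$ and $\delta_q(y)=p_q(y^2)-p_{q-1}(y^2)$. This polynomial has degree at most
$n=2Cq$. We have $|\delta_q(1/N)|\le C'e^{-q}$ for $N\ge N_q=\lceil C'q^2\rceil$, and we
may assume $N_q\ge2n^2$. On the interval $[0,1/N_q]$, Markov's inequality gives
$\|\delta_q'\|_\infty\le2n^2N_q\|\delta_q\|_\infty$. Every point of this interval is
within $\frac12N_q^{-2}$ of some $1/N$ with $N\ge N_q$. Hence
$\|\delta_q\|_\infty\le2C'e^{-q}$, and the $j$-th derivative of $\delta_q$ is at most
$C_jq^{4j}e^{-q}$ on the interval. These bounds are summable in $q$. Now write
$x_N=\sum_{q:\,N_q\le N}\delta_q(1/N)+O(e^{-c\sqrt N})$ and apply Taylor's formula to
each term.
\end{proof}

\begin{prop}\label{p3}
Let $0\le g\le g_0(m,L)$. For all local fields $\cO_j$ and all real
$f_j\in C_0^\infty(\mr\times S^1)$, with no restriction on their supports, there are
numbers $G_h$ such that for every $J$,
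\[
\langle\psi,\cO_1(f_1)\cdots\cO_l(f_l)\psi\rangle=\sum_{h<J}G_hN^{-2h}+O(N^{-2J}).
\]
The truncated Wightman function is $O(N^{2-2l})$. For a Wick polynomial $A$ at time
zero, $\langle\psi,A\psi\rangle$ has an expansion of the same form, whose coefficients
are the absolutely convergent series $\sum_ng^nc_{n,h}(A)$.
\end{prop}

\begin{proof}
Lemma~\ref{l6} passes to the limit $\mu\to\infty$, since the kernels converge in
$\ell^2$ and~\eqref{agmon} is uniform in $\mu$. Using~\eqref{maj} with a matrix size of
order $n^2$, we get $g^n|c_{n,h}(A)|\le C_h2^{-n}(n+1)^{4h}$. The last assertion then
follows from~\eqref{static} and lemma~\ref{l7}.

For the other assertions we restore the cutoff. Let $A^1,\dots,A^l$ be local fields at
time zero. The operators $\tilde A^j=A^jP_{(R+1)N}$ are bounded uniformly in $N$. Put
$\tilde A^j(t)=e^{itH}\tilde A^je^{-itH}$ and
\[
x_N=\langle\psi,\tilde A^1(t_1)\cdots\tilde A^l(t_l)\psi\rangle .
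\]
We claim that $x_N$ satisfies~\eqref{approx}, uniformly for bounded $t_j$ and bounded
$\|A^j\|_1$.

Put $\rho=\rho_0^\sharp$, and fix $\tau_0>0$ with
$g_0\tau_0\|V\|_{\rho^\sharp}\le\frac14$. The vector
$\tilde A^1(t_1)\cdots\tilde A^l(t_l)\psi$ is obtained from $\psi$ by a bounded number of
operations. Each is a multiplication by some $\tilde A^j$ or by $e^{i\tau(H-E)}$ with
$|\tau|\le\tau_0$. Call a family of Wick polynomials $B$, indexed by $q$, {\em tame} if
its degree and its degree in $N^{-2}$ are at most $Cq$, and if $\|B\|_1\le C^q$ for
$N\ge Cq$. We show by induction that after each operation the vector equals
\begin{equation}\label{ind}
B^j\cdots B^l\psi+O(e^{-q})\qquad(N\ge Cq),
\end{equation}
with one tame factor for each field applied so far. The constants may grow from one
operation to the next.

For multiplication by $\tilde A^{j-1}$, put $B^{j-1}=A^{j-1}$. The operator
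$(A^{j-1}-\tilde A^{j-1})B^j\cdots B^l$ vanishes on $\F_{RN}$. By~\eqref{tail} the new
error is at most $C^qe^{-N}$, which is at most $e^{-q}$ when $N/q$ is large enough.

For multiplication by $e^{i\tau(H-E)}$, let $U(s)=e^{isH_0}e^{-isH}$. Let $B^i(s)$ be
the partial sum in~\eqref{ode}, with $q'$ terms and with final value
$B^i(\tau)=e^{i\tau H_0}B^ie^{-i\tau H_0}$. The vector
$U(s)^*B^j(s)\cdots B^l(s)U(s)\psi$ equals $e^{i\tau(H-E)}B^j\cdots B^l\psi$ at $s=\tau$
and $B^j(0)\cdots B^l(0)\psi$ at $s=0$. Its derivative is a sum of terms in which one
factor is replaced by the right side of~\eqref{ode}. Up to a phase, $U(s)\psi$ equals
$e^{isH_0}\psi$, so~\eqref{onpsi} holds for this vector. By lemma~\ref{l1}(a)
and~\eqref{dyson}, the two end values differ by at most
\[
C4^{-q'}\prod_i\|B^i\|_{\rho^\sharp}\le4^{-q'}C^q .
\]
We take $q'$ to be a large multiple of $q$. Then the $B^i(0)$ are tame, and~\eqref{ind}
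holds again. The point is that $\tau_0$ is the same in every step, because $\psi$ is
stationary.

Now apply lemma~\ref{l6} to $B^1\cdots B^l$, keeping the orders below a large multiple
$q''$ of $q$. For $N\ge Cq^2$ the error is at most $Ce^{-q}$. This
proves~\eqref{approx}.

If the multiples are chosen large enough, the same $B^i$ serve for every subproduct of
the fields. Combine the resulting polynomials as in the definition of the truncated
function, and discard the terms of total order at least $q''$ in $g$. By~\eqref{maj}
this costs at most $2^{-q''}C^q$. What remains is a partial sum of the truncated
expectation value of $B^1,\dots,B^l$ in the formal ground state. It consists of connected
contractions, so it is divisible by $N^{-2(l-1)}$. Thus the truncated function
satisfies~\eqref{approx} with polynomials that vanish to order $l-1$ at zero.

Let $\mu\to\infty$. The $x_N$ converge for each $N$. For fixed $q$, the polynomials have
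bounded degree and are uniformly bounded at infinitely many points, so a subsequence of
them converges. Hence~\eqref{approx} and the divisibility hold without cutoff, and
lemma~\ref{l7} gives the expansions of $x_N$ and of its truncated part.

It remains to remove the projections. Let $\tilde\cO(f)$ be defined like $\cO(f)$, with
$\cO(0,f(t,\cdot))P_{(R+1)N}$ under the integral. For a sequence $\varphi$ in the class
${\mathcal D}$ from the proof of proposition~\ref{p2}, we have
\[
\|(\cO(f)-\tilde\cO(f))\varphi\|=O(N^{-J})\qquad\text{for every }J .
\]
For $\Pi_N\varphi$ this follows from~\eqref{tail}. For $(1-\Pi_N)\varphi$ it follows
from~\eqref{hbound} and the boundedness of all energy moments. Since the $\cO_j(f_j)$
preserve ${\mathcal D}$ and the $\tilde\cO_j(f_j)$ are bounded, we can replace the former
by the latter one at a time, starting from the left. The Wightman function therefore
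agrees to all orders in $1/N$ with the integral of $x_N$ over $t_1,\dots,t_l$, where
$A^j=\cO_j(0,f_j(t_j,\cdot))$. The expansion of $x_N$ is uniform, so it can be
integrated.
\end{proof}

In particular, all Wightman functions of the fluctuation fields
$N(\cO(f)-\langle\psi,\cO(f)\psi\rangle)$ converge as $N\to\infty$, and their limits obey
Wick's rule. These fields thus converge to generalized free fields.

\section{Summary and comparison with other approaches}

In two dimensions, the formal series of~\cite{ho} describe the non-perturbative theory.
In small regions they converge at each order in $1/N$ and approximate the exact fields up
to exponentially small errors. For the weakly coupled quartic theory on a cylinder, the
$1/N$ expansion of the vacuum Wightman functions holds for all times. The large $N$
behavior of the truncated functions, discussed on a formal level in the last section
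of~\cite{ho}, is thereby proved for this model.

Several ingredients are adaptations of known ideas. Lemma~\ref{l3} plays the role of the
number operator estimates of Glimm and Jaffe~\cite{gj}. Those estimates are not uniform
in $N$ on the relevant states, which contain of the order of $N^2$ quanta. The form of
lemma~\ref{l3}, with the $\ell^2$ norm of the kernel on the right, is that of Haagerup's
inequality~\cite{ha}, and the doubling in its proof is modelled on the operator
Cauchy-Schwarz inequality, see~\cite{pi}. Young diagrams were used to bound invariant
operators of fermionic matrix models in~\cite{mi}. Norms adapted to Wick products with
operator insertions were introduced at $N=\infty$ in~\cite{chp}. Lemma~\ref{l5} combines
Nelson's choice of a cutoff~\cite{ne} with the removal of a row and a column, which is
familiar from random matrix theory. Proposition~\ref{p2} is an estimate of Agmon's
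type~\cite{ag}. The ansatz $e^S\Omega$ is that of coupled cluster theory~\cite{ck}, and
the iteration in lemma~\ref{l6} is analogous to the treatment of the Schwinger-Dyson
equations in~\cite{gm}. What appears to be new is the use of $\Lambda$ to control the
dynamics and the vacuum.

Several questions remain open. Our threshold $g_0$ depends on $L$, so we have not proved
the expansion for the vacuum in infinite volume. At strong coupling,
proposition~\ref{p2} yields large $N$ limits only along subsequences. The coefficients in
proposition~\ref{p3} are limits of explicit finite sums of graphs, but for large times we
do not claim that they are given by a convergent power series in $g$. Finally, our
arguments need square integrable kernels. They do not cover the dimensions above two, in
which the formal construction of~\cite{ho} remains valid.

\end{document}
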